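\documentclass[aps,pre,11pt]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\begin{document}

\title{Zero temperature entropy, specific heat and level density of the
Sachdev-Ye-Kitaev model from an exact sum rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the low temperature thermodynamics and the tail of the spectrum of the
Sachdev-Ye-Kitaev model with $N$ Majorana fermions and a $q$-body interaction, for
fixed even $q\ge4$ and $N\to\infty$. We derive an exact sum rule that gives the
entropy at any temperature in terms of ratios of the Green's function at neighboring
Matsubara frequencies. We then prove, without any ansatz, that the solution of the
Schwinger-Dyson equations approaches the conformal Green's function with a relative
error $O(\tau^{-\nu})$ for every $\nu<1$. Together these results prove that the
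entropy per particle is $s_0+cT+o(T)$, where $s_0$ has the long predicted value,
$0.2324\ldots$ for $q=4$. For the specific heat coefficient $c$, so far obtained at
fixed $q\ge 4$ from numerical fits, we find a closed formula in terms of the zero
temperature Green's function, and we prove that $c>0$. It follows that the number of
levels below the energy $Ne$ is $e^{NS(e)+o(N)}$, with
$S(e)-s_0\sim\sqrt{2c(e-e_0)}$ close to the ground state energy $Ne_0$.
\end{abstract}

\maketitle

\section{Introduction}

Counting the levels of a system of many fermions is one of the oldest problems of
nuclear physics. For independent particles Bethe \cite{bethe} found that the logarithm
of the level density grows as the square root of the excitation energy. Ensembles with
random few-body interactions \cite{french,bohigas} lead instead to a Gaussian density
in the center of the spectrum \cite{mon}. The Sachdev-Ye-Kitaev (SYK) model
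\cite{sy,kitaev} is expected to show both behaviors, and also a feature that it shares
with nearly extremal black holes: an entropy that stays extensive at zero temperature.

Garc\'ia-Garc\'ia and Verbaarschot \cite{gv16} showed that the fourth and sixth
normalized cumulants of the SYK spectral density vanish for a large number $N$ of
Majorana fermions. By exact diagonalization for $N\le36$ they also tested the low
temperature law
\begin{equation}\label{law}
 \frac1N\log Z(\beta)\approx-\beta e_0+s_0+\frac{c}{2\beta},
\end{equation}
and estimated $s_0\approx0.21$ and $c=0.43\pm0.10$.

The analytical arguments for Eq.~\eqref{law} start from the conformal solution
\cite{sy,pg} of the Schwinger-Dyson equations with the kinetic term omitted. If the
true solution is assumed to approach it, one obtains $s_0$ \cite{gps,kitaev,ms}. The
coefficient $c$ is tied to the leading correction to that solution, whose amplitude is
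fitted numerically unless $q=2$ or $q$ is large \cite{ms,ks}. The most precise fit we
know gives $c=0.396016\ldots$ for $q=4$ \cite{act}. The corresponding tail of the
spectral density has been obtained from the Schwarzian effective theory
\cite{cotler,sw} and from an approximate summation of moments \cite{gv17}.

Rigorous results are more recent. The Gaussian law was proved in \cite{ftw}, and was
extended to mesoscopic scales, with corrections to all orders in $1/N$, in \cite{bc}.
The free energy at high temperature was found in \cite{gpsz}, and bounds on the ground
state energy that are sharp at large $q$ in \cite{bkm}. The closest earlier work is
that of He \cite{he}, who proved that the Schwinger-Dyson equations give the free
energy at every fixed temperature, and deduced the first term of Eq.~\eqref{law}. To
our knowledge the other two terms have not been proved. The introduction of \cite{bc}
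also credits \cite{he} with the order of magnitude of the Green's function at low
temperature, and we claim no novelty for bounds of that type. They are not enough for
our purpose, because $s_0$ depends on the exact limit of the Green's function and $c$
on the rate at which it is approached.

Here we prove Eq.~\eqref{law} in full for every even $q\ge4$. There are four main
results. The first is an exact sum rule for the entropy at any temperature,
Eq.~\eqref{sumrule}. The second is a proof of the conformal limit with an error bound,
Eq.~\eqref{conf}. The third is the expansion \eqref{main}, with the formula
\eqref{cformula} for $c$ and a proof that $c>0$. The fourth is the level density near
the ground state, Eq.~\eqref{edge}. The value of $s_0$ and the form of these
asymptotic laws were predicted in the works cited above, and our contribution to them
is the proof. We have not found the identities \eqref{sumrule} and \eqref{cformula} in
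the literature, even in heuristic form.

In section II we define the model and state what we take from \cite{he}. Section III
treats the thermodynamics and section IV the spectral density. Section V lists what
remains open. The proof of the conformal limit and the properties of the zero
temperature solution are given in two appendices.

\section{The model and its large $N$ equations}

For even $N$ and fixed even $q\ge4$ the Hamiltonian is
\begin{equation}
 H=i^{q/2}\sum_{i_1<\dots<i_q}J_{i_1\dots i_q}\,\chi_{i_1}\cdots\chi_{i_q},
 \qquad \{\chi_i,\chi_j\}=\delta_{ij}.
\end{equation}
The couplings are independent centered Gaussian variables of variance
$(q-1)!/N^{q-1}$. For $q=4$ this is the model of \cite{gv16} with $J=1$. We write
\begin{equation}
 Z(\beta)=\Tr\,e^{-\beta H},\qquad T=\frac1\beta,\qquad
 \Delta=\frac1q,\qquad \alpha=\frac12-\Delta\in\left[\tfrac14,\tfrac12\right).
\end{equation}

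Let $\theta=\tau/\beta\in(0,1)$ be the rescaled imaginary time. The Matsubara
frequencies are $\omega_x=2\pi x$ with $x$ a half-integer. Sums over $x$ run over
$\frac12,\frac32,\dots$ unless stated otherwise. For a function with
$F(1-\theta)=F(\theta)$ we use the sine coefficients
\begin{equation}
 \widetilde F(x)=\int_0^1F(\theta)\sin(\omega_x\theta)\,d\theta ,
\end{equation}
which are odd in $x$. Parseval's identity reads
$\int_0^1F_1F_2=2\sum_x\widetilde F_1\widetilde F_2$.

We call $F$ a Lehmann function if there is a finite positive measure $\rho_F$ on
$[0,\infty)$ such that
\begin{equation}\label{lehmann}
 F(\theta)=\int\rho_F(d\eps)\,\frac{\cosh[\eps(\frac12-\theta)]}{2\cosh(\eps/2)},
 \qquad\text{and hence}\qquad
 \widetilde F(x)=\int\rho_F(d\eps)\,\frac{\omega_x}{\omega_x^2+\eps^2}.
\end{equation}
The second formula defines $\widetilde F$ for all real $x>0$. A Lehmann function is
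positive and nonincreasing on $(0,\frac12]$. By the addition formula for $\cosh$,
products of Lehmann functions are Lehmann functions. For $x\ge\frac12$ and $j\ge1$,
\begin{equation}\label{lbounds}
 |\partial_x^j\widetilde F(x)|\le j!\,x^{-j}\widetilde F(x),\qquad
 F(1/\omega_x)\le\omega_x\widetilde F(x)\le2F(0).
\end{equation}
The first bound follows from $\omega/(\omega^2+\eps^2)=\mathrm{Re}\,(\omega+i\eps)^{-1}$.
For the second, note that $\rho_F$ has mass $2F(0)$, that the kernel in
Eq.~\eqref{lehmann} is at most $e^{-\eps\theta}$ for $\theta\le\frac12$, and that
$e^{-t}\le1/(1+t^2)$ for $t\ge0$.

The Schwinger-Dyson equations are
\begin{equation}\label{sd}
 \frac1{g_x}=\omega_x+\sigma_x,\qquad \Sigma=\beta^2G^{q-1},\qquad
 g_x=\widetilde G(x),\quad\sigma_x=\widetilde\Sigma(x),
\end{equation}
for all half-integers $x$. We use three results of He \cite{he}.

(i) For each $\beta\ge0$, exactly one Lehmann function $G=G_\beta$ with $G(0)=\frac12$
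solves Eq.~\eqref{sd}. It is continuous in $\beta$ in the uniform norm (Lemma 2.4 of
\cite{he}).

(ii) For each $\beta>0$ the ensemble average of $N^{-1}\log Z(\beta)$ converges to
$\ell(\beta)$, where
\begin{equation}\label{ell}
 \ell(0)=\frac12\log2,\qquad \ell'(\beta)=\frac\beta q\int_0^1G_\beta^q\,d\theta
\end{equation}
(Theorem 1.1 of \cite{he}). Moreover, $\log Z$ is a Lipschitz function of the
standardized couplings with a constant bounded in $N$ (proof of Lemma 2.1 there). By
Gaussian concentration the convergence therefore also holds almost surely.

(iii) The lowest eigenvalue satisfies
$E_{\min}/N\to e_0=-\lim_{\beta\to\infty}\ell(\beta)/\beta$ almost surely (Theorem 1.3
of \cite{he}).

The energy and the entropy per particle are $e(T)=-\ell'(\beta)$ and
$s(T)=\ell(\beta)-\beta\ell'(\beta)$.

\section{Thermodynamic properties}

\subsection{An exact sum rule for the entropy}

In this subsection $\beta$ is fixed. For $n=1,2,\dots$ we define
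\begin{equation}
 r_n=\frac{g_{n+1/2}}{g_{n-1/2}},\qquad
 r_n^0=\frac{n-\frac12}{n+\frac12},\qquad
 r_n^c=\frac{n-\alpha}{n+\alpha}.
\end{equation}
The last two are the values of $r_n$ for the free and for the conformal Green's
function. We show that at every temperature
\begin{equation}\label{sumrule}
 s(T)=s_0+\sum_{n=1}^\infty\Psi_n(r_n),\qquad
 \Psi_n(r)=(n+\alpha)\int_{r_n^c}^{r}\frac{(1-t)(t-r_n^c)}{2t^2}\,dt,
\end{equation}
where
\begin{equation}\label{s0}
 s_0=\int_0^{\alpha}\pi t\cot(\pi t)\,dt>0 .
\end{equation}

We first write $s$ as a sum over frequencies. Put $z_x=\omega_xg_x$. By
Eqs.~\eqref{lbounds} and \eqref{sd}, $1-z_x=g_x\sigma_x=O(x^{-2})$. Consider the usual
large $N$ action \cite{ms} with the self-energy eliminated,
\begin{equation}
 I_\beta[F]=\sum_x\left(\omega_x\widetilde F-1-\log\omega_x\widetilde F\right)
 +\frac{\beta^2}{2q}\int_0^1F^q\,d\theta .
\end{equation}
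Both terms are convex in $F$. For $F=G_{\beta'}$ this gives
\[
 I_\beta[F]-I_\beta[G_\beta]\ge
 \sum_x\left(\omega_x-1/g_x+\sigma_x\right)\big(\widetilde F(x)-g_x\big)=0 .
\]
Hence $I_{\beta'}[G_{\beta'}]-I_\beta[G_\beta]$ lies between
$\frac{\beta'^2-\beta^2}{2q}\int G_{\beta'}^q$ and
$\frac{\beta'^2-\beta^2}{2q}\int G_\beta^q$. By (i), $I_\beta[G_\beta]$ has the same
derivative as $\ell$, and it vanishes at $\beta=0$. Thus
$\ell=\frac12\log2+I_\beta[G_\beta]$. Parseval's identity gives
$\beta^2\int G^q=2\sum_x(1-z_x)$, so that
\begin{equation}\label{sfreq}
 s=\frac12\log2-\sum_x\log z_x-(1+\Delta)\sum_x(1-z_x).
\end{equation}

At low temperature each sum in Eq.~\eqref{sfreq} is of order $\beta$, while $s$ is
bounded. The cancellation can be made explicit with the Ward identity for the
$SL(2,\mathbb R)$ generator $\sin(2\pi\theta)\partial_\theta$. A conformal Ward
identity on the thermal circle also underlies the gradient formula for boundary
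entropy of Friedan and Konechny \cite{fk}. From $\Sigma=\beta^2G^{q-1}$ we have
\begin{equation}\label{ward}
 \int_0^1\sin(2\pi\theta)\left[(q-1)\Sigma G'-G\Sigma'\right]d\theta=0 .
\end{equation}
We evaluate this integral in the basis $\cos\omega_x\theta$. For $F=G$ or $\Sigma$, the
coefficients of $F'$ are $\omega_x\widetilde F(x)-2F(0)$. For $G'$ they equal $z_x-1$
and are summable, so $G'$ and $\Sigma'$ are bounded and Parseval's identity applies.
The coefficients of $F\sin2\pi\theta$ are
$\frac12[\widetilde F(x+1)-\widetilde F(x-1)]$. Their sum telescopes to zero, so the
constants $2F(0)$ drop out and Eq.~\eqref{ward} becomes
\[
 \sum_x x\left[(q-1)g_x(\sigma_{x+1}-\sigma_{x-1})-\sigma_x(g_{x+1}-g_{x-1})\right]=0 .
\]
Let the subscripts $\pm$ stand for $x=n\pm\frac12$. We collect the terms that contain
the same two frequencies and divide by $q$. The term left over at a cutoff $X$ is
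$O(1/X)$. We find
\begin{equation}\label{ward2}
 \alpha(1-z_{1/2})+\sum_{n\ge1}\left[(n-\alpha)g_-\sigma_+-(n+\alpha)g_+\sigma_-\right]=0 .
\end{equation}

Next we eliminate $\sigma$ with Eq.~\eqref{sd},
\[
 g_-\sigma_+=\frac1{r_n}-\frac1{r_n^0}+\frac{1-z_-}{r_n^0},\qquad
 g_+\sigma_-=r_n-r_n^0+(1-z_+)r_n^0 .
\]
For $x\ge\frac32$ the total coefficient of $1-z_x$ in Eq.~\eqref{ward2} is
\[
 \frac{(x+\Delta)(x+1)-(x-\Delta)(x-1)}{x}=2(1+\Delta),
\]
and for $x=\frac12$ it is $\alpha+3(\frac12+\Delta)=2(1+\Delta)$ as well. Therefore
\begin{equation}
 -(1+\Delta)\sum_x(1-z_x)=\frac12\sum_{n\ge1}
 \left[(n-\alpha)\left(\frac1{r_n}-\frac1{r_n^0}\right)-(n+\alpha)(r_n-r_n^0)\right].
\end{equation}
The left side is exactly the last term of Eq.~\eqref{sfreq}. For the other sum,
$z_+/z_-=r_n/r_n^0$ and a summation by parts give
$-\sum_x\log z_x=\sum_nn\log(r_n/r_n^0)$. We arrive at
\begin{equation}\label{sphi}
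 s=\frac12\log2+\sum_{n\ge1}\left[\Phi_n(r_n)-\Phi_n(r_n^0)\right],\qquad
 \Phi_n(r)=n\log r+\frac{n-\alpha}{2r}-\frac{(n+\alpha)r}{2}.
\end{equation}

Since $\Phi_n'(r)=(n+\alpha)(1-r)(r-r_n^c)/2r^2$, we have
$\Psi_n(r)=\Phi_n(r)-\Phi_n(r_n^c)$. It remains to evaluate the constant
$\frac12\log2+\sum_n[\Phi_n(r_n^c)-\Phi_n(r_n^0)]$. At $\alpha=\frac12$ it equals
$\frac12\log2=\int_0^{1/2}\pi t\cot(\pi t)\,dt$. Because $\Phi_n'(r_n^c)=0$, its
derivative with respect to $\alpha$ is the uniformly convergent series
\[
 \sum_{n\ge1}\left[\frac{1/2}{n^2-1/4}-\frac{2\alpha^2}{n^2-\alpha^2}\right]
 =\pi\alpha\cot\pi\alpha .
\]
The constant is thus $s_0$, which proves Eq.~\eqref{sumrule}.

\subsection{The conformal limit}

To use the sum rule we have to control $r_n-r_n^c$. In our notation the conformal
Green's function \cite{pg,ms} is
\begin{equation}\label{gc}
 G_c(\theta)=\frac{B}{(2\beta\sin\pi\theta)^{2\Delta}},\qquad
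 B^q=4\pi\alpha\tan\pi\Delta .
\end{equation}
In appendix A we prove the following. For every $0<\nu<1$ there is a constant $C$,
depending only on $q$ and $\nu$, such that for all $\beta\ge1$
\begin{equation}\label{conf}
 \left|\frac{G(\tau/\beta)}{G_c(\tau/\beta)}-1\right|\le\frac{C}{\tau^{\nu}},
 \qquad 0<\tau\le\frac\beta2 ,
\end{equation}
and
\begin{equation}\label{ratio}
 |r_n-r_n^c|\le\frac Cn\min\left\{1,(n/\beta)^{3/5}\right\},\qquad n\ge1 .
\end{equation}
The correction predicted in \cite{ms} is of order $1/\tau$, so no exponent larger than
one is expected in Eq.~\eqref{conf}. In Eq.~\eqref{ratio} all that matters is that the
exponent exceeds $\frac12$.

\subsection{Zero temperature entropy and specific heat}

At zero temperature the Schwinger-Dyson equations are equations for a probability
measure $\rho$ on $[0,\infty)$. With $\rho_\Sigma=2^{2-q}\rho^{*(q-1)}$, where $*$
denotes convolution, they read
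\begin{equation}\label{sd0}
 \frac1{g_0(\omega)}=\omega+\sigma_0(\omega),\qquad
 g_0(\omega)=\int\frac{\omega\,\rho(d\eps)}{\omega^2+\eps^2},\qquad
 \sigma_0(\omega)=\int\frac{\omega\,\rho_\Sigma(d\eps)}{\omega^2+\eps^2},
\end{equation}
for all $\omega>0$. In appendix B we show that they have a unique solution, and that
$\beta\,\widetilde G(\beta\omega/2\pi)\to g_0(\omega)$ locally uniformly as
$\beta\to\infty$, together with the first derivative. We define the running exponent
\begin{equation}
 y(\omega)=-\frac{d\log g_0}{d\log\omega}.
\end{equation}
For the conformal solution it equals $2\alpha$, and it tends to $1$ as
$\omega\to\infty$.

With $n=n(\omega)=\lceil\beta\omega/2\pi\rceil$, the sum rule can be written as
\begin{equation}\label{riemann}
 \beta(s-s_0)=\int_0^\infty\frac{\beta^2}{2\pi}\,\Psi_{n}(r_{n})\,d\omega .
\end{equation}
At fixed $\omega$ and $\beta\to\infty$ we have $n(1-r_n)\to y(\omega)$ and
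$n(1-r_n^c)\to2\alpha$. Hence
\[
 n^2\Psi_n(r_n)\to\frac12\int_{2\alpha}^{y}t(t-2\alpha)\,dt
 =\frac16(y-2\alpha)^2(y+\alpha).
\]
By Eq.~\eqref{lbounds}, $r_n^0\le r_n\le1/r_n^0$, and $r_n^c$ lies in the same
interval. There $t\ge\frac13$ and $|1-t|\le2/n$, so
$|\Psi_n(r_n)|\le C(r_n-r_n^c)^2$. By Eq.~\eqref{ratio} the integrand of
Eq.~\eqref{riemann} is then bounded by $C\min\{\omega^{-2},\omega^{-4/5}\}$, which is
integrable. Dominated convergence gives $\beta(s-s_0)\to c$, with
\begin{equation}\label{cformula}
 c=\frac\pi3\int_0^\infty\frac{d\omega}{\omega^2}
 \left[y(\omega)-1+\frac2q\right]^2\left[y(\omega)+\frac12-\frac1q\right]<\infty .
\end{equation}
In appendix B we also prove that $y(\omega)>-\frac14$. The last factor is therefore
positive for $q\ge4$. Since $y\to1$ at large $\omega$, we conclude that $c>0$.

The free energy $-T\ell$ has derivative $-s$ with respect to $T$ and tends to $e_0$ as
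$T\to0$. Integrating, we obtain our main result: for every even $q\ge4$, as $T\to0$,
\begin{equation}\label{main}
\begin{gathered}
 \lim_{N\to\infty}\frac1N\log Z(\beta)=-\beta e_0+s_0+\frac c{2\beta}+o(1/\beta),\\
 s(T)=s_0+cT+o(T),\qquad e(T)=e_0+\frac c2T^2+o(T^2),
\end{gathered}
\end{equation}
with $s_0>0$ given by Eq.~\eqref{s0} and $c>0$ by Eq.~\eqref{cformula}. The limit in
$N$ holds almost surely and on average. For $q=4$,
\begin{equation}
 s_0=\frac{\log2}8+\frac{\mathcal C}{2\pi}=0.2324\ldots,\qquad
 c=\frac\pi3\int_0^\infty\frac{d\omega}{\omega^2}
 \left(y-\frac12\right)^2\left(y+\frac14\right),
\end{equation}
where $\mathcal C$ is Catalan's constant. This value of $s_0$ is the one predicted in
\cite{gps,kitaev,ms}.

Equation \eqref{cformula} can be compared with the two solvable cases. These checks
are not part of the proof. For $q=2$ we have $y=\omega/\sqrt{\omega^2+4}$ and the
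formula gives $c=\pi/6$, the Sommerfeld coefficient of the semicircle. For large $q$,
the leading order solution of \cite{ms} gives
\[
 y-2\alpha\approx\frac{2\omega}q\int_0^\infty\frac{\sin\omega\tau}{1+\mathcal J\tau}\,d\tau,
 \qquad \mathcal J^2=q\,2^{1-q}.
\]
Parseval's identity then yields $c\approx\pi^2/(q^2\mathcal J)$, in agreement with
\cite{ms}.

\section{The spectral density}

We now turn to the number $\mathcal N(E)$ of eigenvalues below $E$. Since $H$ and $-H$
have the same distribution, (ii) gives $N^{-1}\log Z(\beta)\to\ell(|\beta|)$ almost
surely for all rational $\beta$, and by convexity for all real $\beta$. The limit is
finite and differentiable on the whole line. The G\"artner-Ellis theorem (Theorem
2.3.6 of \cite{dz}) then gives a large deviation principle for the empirical
distribution of the $E_k/N$, with rate function $\frac12\log2-S(e)$, where
$S(e)=\inf_\beta[\beta e+\ell(|\beta|)]$. The function $S$ is even, concave and
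continuous on $(e_0,-e_0)$. Hence, almost surely,
\begin{equation}\label{count}
 \lim_{N\to\infty}\frac1N\log\mathcal N(Ne)=S(e),\qquad e_0<e\le0 .
\end{equation}
Near the center, Eq.~\eqref{ell} gives $S(e)=\frac12\log2-q2^{q-1}e^2+o(e^2)$. This is
the Gaussian of \cite{gv16}. Up to this point we have only used \cite{he}.

The behavior at the edge follows from Eq.~\eqref{main}. We have $S(e(T))=s(T)$. The
function $e(T)$ is continuous and nondecreasing, and it is larger than $e_0$ for $T>0$
because $c>0$. Eliminating $T$ we find
\begin{equation}\label{edge}
 S(e)=s_0+\sqrt{2c(e-e_0)}\,\big(1+o(1)\big),\qquad e\downarrow e_0 .
\end{equation}
This is Bethe's square root law on top of an extensive constant.

By (iii), for $e<e_0$ and large $N$ there are no levels below $Ne$. The exponential
growth rate of the level density therefore does not fall continuously to zero at the
edge, as it would for a Gaussian, but ends at the value $s_0$. Equivalently, for
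$0\le a<\frac12\log2$, the level with index $\lceil e^{aN}\rceil$ has excitation
energy $o(N)$ if and only if $a\le s_0$. For $q=4$ these levels carry about two thirds
of the total entropy $\frac N2\log2$.

\section{Outlook and conclusions}

We have proved that the SYK model has the predicted zero temperature entropy, that the
next term of the entropy is linear in $T$ with a strictly positive coefficient, and
that the level density obeys a Bethe law close to the ground state. The main tool is a
sum rule in which every term vanishes quadratically at the conformal solution.

All statements refer to the limit $N\to\infty$ taken before $T\to0$. They do not cover
the one-loop factor $\beta^{-3/2}$, the square root tail at excitation energies of
order $1/N$, or the level correlations, all of which were studied numerically in
\cite{gv16}. The linear specific heat is established in the integrated form
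\eqref{main}, and we have not differentiated the error term. We have not evaluated
Eq.~\eqref{cformula} numerically; a comparison with \cite{act} would be a sharp test.
It would also be interesting to find the corresponding sum rules for complex fermions
at finite chemical potential and for supersymmetric models.

\appendix

\section{Proof of the conformal limit}

In this appendix $\beta\ge1$. The letter $C$ denotes positive constants that depend
only on $q$ and on the exponents in use. We first derive bounds of the right order of
magnitude. A weighted positivity argument then gives convergence with a small
exponent, and a maximum principle raises the exponent to any value below one.

\subsection{Notation and a priori bounds}

Let $U=\beta^{2\Delta}G$, $V=U^{q-1}$, $u=\widetilde U$, $v=\widetilde V$ and $f=1/u$.
At half-integers, Eq.~\eqref{sd} becomes
\begin{equation}\label{sdres}
 f=v+\eta x,\qquad \eta=2\pi\beta^{-2\Delta},\qquad
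 \eta x=2\pi x^{2\alpha}(x/\beta)^{2\Delta}.
\end{equation}
For $P_a=(2\sin\pi\theta)^{-2a}$ with $0<a<1$, a standard beta integral gives
\begin{equation}\label{pa}
 \widetilde P_a(x)=\lambda_ah_a(x),\qquad
 h_a(x)=\frac{\Gamma(x+a)}{\Gamma(x+1-a)}\sim x^{2a-1},\qquad
 \lambda_a=\frac1{2\Gamma(2a)\sin\pi a}.
\end{equation}
Put $U_c=BP_\Delta$ and $V_c=U_c^{q-1}=B^{q-1}P_{1-\Delta}$, with sine coefficients
$u_c$ and $v_c$. Since $B^q\lambda_\Delta\lambda_{1-\Delta}=1$, we have $u_cv_c=1$. We
write $\delta U=U-U_c$, and similarly $\delta V$, $\delta u$, $\delta v$. We also set
\begin{equation}\label{df}
 \delta f=f-v_c=\delta v+\eta x=-\frac{\delta u}{uu_c},\qquad \zeta=\log\frac u{u_c}.
\end{equation}

Equation \eqref{sdres} implies $uv\le1$. By Eq.~\eqref{lbounds},
$U(1/\omega_x)^q\le\omega_x^2uv\le\omega_x^2$. Monotonicity then gives
$U\le C\theta^{-2\Delta}$ on $(0,\frac12]$. If $F$ is positive and nonincreasing on
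$(0,\frac12]$, its sine integral is bounded by the first half period, so that
$\widetilde F(x)\le2\omega_x\int_0^{\min(1,1/x)/2}\theta F\,d\theta$. Applying this to
$U$ and $V$ we get
\begin{equation}\label{apriori}
 u\le Cx^{-2\alpha},\qquad v\le Cx^{2\alpha},\qquad
 f\le Cx^{2\alpha}(1+x/\beta)^{2\Delta}.
\end{equation}
By Eq.~\eqref{lbounds} these bounds extend to real $x\ge\frac12$, and each derivative
gains a factor $1/x$. The same is true for $u_c$ and $v_c$ by Stirling's formula. In
particular
\begin{equation}\label{zeta}
 |\zeta(x)|\le C\quad(x\le10\beta),\qquad
 |\partial_x^j\zeta(x)|\le C_jx^{-j}\quad(j\ge1).
\end{equation}

We shall multiply by weights $w(\theta)=2\sum_{k\ge1}w_k(1-\cos2\pi k\theta)$ with
summable $w_k\ge0$. If $\theta(1-\theta)F$ is integrable, dominated convergence gives
\begin{equation}\label{lw}
 \widetilde{wF}=L_w\widetilde F,\qquad
 (L_w\phi)(x)=\sum_{k\ge1}w_k\left[2\phi(x)-\phi(x+k)-\phi(x-k)\right].
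\end{equation}
Here sequences are extended to negative half-integers as odd functions. The operator
$L_w$ annihilates $\phi(x)=x$, so that $L_w\delta v=L_w\delta f$. The kinetic term
thus drops out of the equations below.

\subsection{Convergence with a small exponent}

We say that the bound $(A_\nu)$ holds if, for all half-integers $x>0$ and all
$\beta\ge1$,
\begin{equation}
 |\delta u(x)|\le Cx^{-2\alpha}(x/\beta)^\nu .
\end{equation}
For $x>\beta$ this follows from Eq.~\eqref{apriori}. We now prove it for some $\nu>0$.

Let $M=\lceil\beta\rceil$ and $1<\gamma\le\frac54$. Take $w_k=k^{-1-\gamma}$ for
$1\le k\le2M$, and $w_k=0$ otherwise. Since $\delta U\,\delta V\ge0$ pointwise,
\begin{equation}\label{mono}
 0\le\int_0^1w\,\delta U\,\delta V\,d\theta
 =\frac12\sum_{x,x'\in\mathbb Z+1/2}w_{|x-x'|}
 (\delta u_x-\delta u_{x'})(\delta f_x-\delta f_{x'}).
\end{equation}
To justify the equality, note that at fixed $\beta$ the coefficients
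$L_w\delta v=O(x^{2\alpha-2})$ are summable. The sine series of $w\,\delta V$ thus
converges uniformly and can be integrated against $\delta U\in L^1$. Symmetrizing the
sum with a cutoff $X$ leaves boundary terms $O(X^{-2\alpha})$, which tend to zero.

We first bound the pairs with $X=\max(|x|,|x'|)>M$. Let $Y=\min(|x|,|x'|)$. We use
Eq.~\eqref{apriori} directly if $|x-x'|\ge X/2$, and the bounds on the first
derivatives otherwise. In both cases
\[
 |\delta u_x-\delta u_{x'}|\,|\delta f_x-\delta f_{x'}|
 \le C\,\frac{|x-x'|^2}{X^2}\left(\frac XY\right)^{2\alpha}
 \left(\frac X\beta\right)^{2\Delta}.
\]
At fixed $X$, the sum of $|x-x'|^{1-\gamma}(X/Y)^{2\alpha}$ over
$0<|x-x'|\le2M$ is at most $CM^{2-\gamma}$. For $Y\ge X/2$ this is immediate. For
$Y<X/2$ we have $M/2<|x-x'|$ and $X<4M$, and we use $2\alpha<1$. Since
$\sum_{X>M}X^{-2}(X/\beta)^{2\Delta}\le C/M$, these pairs contribute at most
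$C\beta^{1-\gamma}$ to Eq.~\eqref{mono}.

Call the contribution of the remaining pairs $-Q$. We have shown that
$Q\le C\beta^{1-\gamma}$, and we now bound $Q$ from below. For $x>0$ let
$m=\sqrt{uu_c}$ and $\xi=2\sinh(\zeta/2)$, so that $\delta u=m\xi$ and
$\delta f=-\xi/m$. With $w_\pm=w_{|x\pm x'|}$ and $l=\log(m_x/m_{x'})$,
\begin{equation}\label{Q}
 Q=\sum_{0<x,x'<M}\left[(w_-+w_+)(\xi_x^2+\xi_{x'}^2)
 -2(w_--w_+)\,\xi_x\xi_{x'}\cosh l\right].
\end{equation}
Let $t=|\log(x/x')|$. Equation \eqref{lbounds} gives $|\log(u_x/u_{x'})|\le t$. For
$u_c$, convexity of $\mathrm{artanh}$ gives
$|\log r_n^c|=2\,\mathrm{artanh}(\alpha/n)\le2\alpha|\log r_n^0|$, so the
corresponding bound is $2\alpha t$. Hence
\[
 |l|\le\kappa t,\qquad \kappa=\tfrac12(1+2\alpha)=1-\Delta<1 .
\]
This is the step where the positivity of the Lehmann measure is decisive.

For $x\ne x'$ we have $w_-/w_+=\coth^{1+\gamma}(t/2)>1$. Using
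$2|\xi_x\xi_{x'}|\le\xi_x^2+\xi_{x'}^2$, the summand of Eq.~\eqref{Q} is at least
$(\xi_x^2+\xi_{x'}^2)\,w_+\Omega_\gamma(t)$, where
\[
 \Omega_\gamma(t)=2\cosh^2(\kappa t/2)-2\sinh^2(\kappa t/2)\coth^{1+\gamma}(t/2).
\]
For $x=x'$ the summand has the same form with $\Omega_\gamma$ replaced by $2$. Now
\begin{align*}
 \Omega_1(t)&=2-2\,\frac{\sinh^2(\kappa t/2)}{\sinh^2(t/2)}\ge2(1-\kappa^2),\\
 \Omega_1(t)-\Omega_\gamma(t)&\le2(\gamma-1)\sinh^2\frac{\kappa t}2\,
 \coth^{9/4}\frac t2\,\log\coth\frac t2\le C(\gamma-1)\,t^{-1/2}.
\end{align*}
With constants independent of $\gamma$, we also have
\[
 \sum_{0<x'\le x}(x+x')^{-1-\gamma}\ge\frac{x^{-\gamma}}8,\qquad
 \sum_{x'>0,\;x'\ne x}(x+x')^{-1-\gamma}\,t^{-1/2}\le Cx^{-\gamma}.
\]
We fix $\gamma>1$ so close to one that the positive term dominates. Since
$|\xi|\ge|\zeta|$, we obtain
\begin{equation}\label{l2}
 \sum_{0<x<M}x^{-\gamma}\zeta_x^2\le CQ\le C\beta^{1-\gamma}.
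\end{equation}
Let $x\le\beta$. By Eq.~\eqref{zeta}, $|\zeta_{x'}|\ge|\zeta_x|/2$ for at least
$x|\zeta_x|/C$ half-integers $0<x'\le x$. Equation \eqref{l2} then gives
$|\zeta_x|^3\le C(x/\beta)^{\gamma-1}$. This proves $(A_\nu)$ with $\nu=(\gamma-1)/3$.

\subsection{From frequency to time}

Suppose that $(A_\nu)$ holds with $0<\nu<1$, and let $D=\delta U/U_c$. We claim that
for every $0\le\mu<\nu$
\begin{equation}\label{time}
 |D(\theta)|+\theta|D'(\theta)|\le C(\beta\theta)^{-\mu},\qquad 0<\theta\le\tfrac12 .
\end{equation}
As a distribution, $\delta U=2\sum_x\delta u_x\sin\omega_x\theta$. We split this series
with a smooth dyadic partition of unity into pieces supported on $x$ of order
$\Lambda=1,2,4,\dots$. For $j=0,1$, the $j$-th derivative of one piece obeys two
bounds. From $(A_\nu)$ it is at most $C\Lambda^{2\Delta+j}(\Lambda/\beta)^\nu$. After
$p$ summations by parts, with the derivative bounds that follow Eq.~\eqref{apriori}, it
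is at most $C_p\Lambda^{2\Delta+j}(\Lambda\theta)^{-p}$ for any $p\ge0$. The geometric
mean of the two bounds, with weights $\mu/\nu$ and $1-\mu/\nu$ and with $p$ either
zero or large, gives
\[
 C\Lambda^{2\Delta+j}(\Lambda/\beta)^\mu\min\{1,(\Lambda\theta)^{-3}\}.
\]
Since $0<2\Delta+j+\mu<3$, the sum over $\Lambda$ is at most
$C\theta^{-2\Delta-j}(\beta\theta)^{-\mu}$. Dividing by $U_c$ proves Eq.~\eqref{time}.

\subsection{Raising the exponent}

We show that $(A_\nu)$, with $0<\nu<1$, implies $(A_{\nu'})$ for every
$0<\nu'<\min(2\nu,1)$. We use the weight
$W=U_c/V_c=B^{2-q}(2\sin\pi\theta)^{4\alpha}$. It has the form required for
Eq.~\eqref{lw}, with $W_k$ a positive multiple of
$\Gamma(k-2\alpha)/\Gamma(k+1+2\alpha)$. These coefficients are positive, decreasing
and $O(k^{-1-4\alpha})$.

From $V=U^{q-1}$ we have
\[
 W\delta V=(q-1)\delta U+R,\qquad R=U_c\left[(1+D)^{q-1}-1-(q-1)D\right].
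\]
Equation \eqref{time} with $\mu=0$ and with $\mu=\nu'/2$ gives
$|R|+\theta|R'|\le C\theta^{-2\Delta}(\beta\theta)^{-\nu'}$. To bound $\widetilde R$ we
use $|\sin\omega_x\theta|\le\omega_x\theta$ for $\theta<1/(4x)$ and integrate by parts
on the rest of $(0,\frac12)$. Together with Eqs.~\eqref{df} and \eqref{lw} this yields
\begin{equation}\label{linear}
 \mathcal L\,\delta f=\widetilde R,\qquad \mathcal L=L_W+(q-1)uu_c,\qquad
 |\widetilde R(x)|\le Cx^{-2\alpha}(x/\beta)^{\nu'} .
\end{equation}

The operator $\mathcal L$ obeys a maximum principle. For an odd sequence
$\phi=o(x^2)$ for which the series \eqref{lw} converges, and for $x>0$,
\[
 (L_W\phi)(x)=\sum_{x'>0,\;x'\ne x}(W_{|x-x'|}-W_{x+x'})(\phi_x-\phi_{x'})
 +2\phi_x\sum_{x'>0}W_{x+x'} .
\]
Hence $\mathcal L\phi<0$ at any point where $\phi$ attains a negative minimum over
$x>0$.

We next construct a barrier. Since $WP_a=B^{2-q}P_{a-2\alpha}$, Eq.~\eqref{pa} gives
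\begin{equation}\label{lh}
 L_Wh_a=B^{2-q}\,\frac{\lambda_{a-2\alpha}}{\lambda_a}\,h_{a-2\alpha}
\end{equation}
for $2\alpha<a<1$. At fixed $x$ and large $k$,
$h_a(x+k)+h_a(x-k)=h_a(k+x)-h_a(k-x)=O(k^{2\,\mathrm{Re}\,a-2})$. Both sides of
Eq.~\eqref{lh} are therefore analytic in the strip
$2\alpha<\mathrm{Re}\,a<1+2\alpha$, and the identity holds throughout it.

We take $h=h_a$ with $a=1-\Delta+\nu'/2$. It is positive for $x\ge\frac12$, and
$h\sim x^{2\alpha+\nu'}$. As $x\to\infty$, Eq.~\eqref{lh} gives
$L_Wh/[(q-1)u_c^2h]\to-K(\nu')$, where
\begin{equation}
 K(\nu)=\frac1{q-1}\,
 \frac{\Gamma(2\Delta)\,\Gamma(2-2\Delta+\nu)}{\Gamma(2-2\Delta)\,\Gamma(2\Delta+\nu)}\,
 \frac{\sin\pi(\nu/2-\Delta)}{\sin\pi(\nu/2+\Delta)} .
\end{equation}
This is the reciprocal of the ladder kernel eigenvalue of \cite{kitaev,ms} at
conformal weight $1+\nu$. For $0<\nu\le2\Delta$ we have $K\le0$. On $(2\Delta,1]$ both
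the ratio of gamma functions and the ratio of sines are positive and increasing, and
$K(1)=1$. Hence $K(\nu')<1$.

It follows that $[L_W+(q-1)u_c^2]h\ge u_c^2h/C$ for all but finitely many $x$. Since
$WV_c=U_c$, we also have $[L_W+(q-1)u_c^2]v_c=q\,u_c^2v_c$ for all $x$. For a large
constant $C_0$, the sequence $\psi=h+C_0v_c$ therefore satisfies
\[
 [L_W+(q-1)u_c^2]\psi\ge2\eps_0\,u_c^2\psi\qquad\text{for all }x>0,
\]
with some $\eps_0>0$. It does not depend on $\beta$, and it is bounded above and below
by multiples of $x^{2\alpha+\nu'}$. By $(A_\nu)$ there is an $\eps_1>0$, independent of
$\beta$, such that $(q-1)|u/u_c-1|\le\eps_0$ for $x\le\eps_1\beta$. In that range
\begin{equation}\label{barrier}
 \mathcal L\psi\ge\eps_0\,u_c^2\psi\ge x^{-2\alpha+\nu'}/C .
\end{equation}

Finally, let $\iota=1$ if $\nu'<2\Delta$ and $\iota=0$ otherwise, and define
\[
 \phi_\pm=C_1\beta^{-\nu'}\psi+\iota\,\eta x\pm\delta f .
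\]
We choose $C_1$ large and independent of $\beta$. For $x>\eps_1\beta$ we have
$\phi_\pm\ge0$, by Eq.~\eqref{sdres} and $|\delta f|\le\eta x+Cx^{2\alpha}$. For
$x\le\eps_1\beta$ we have $\mathcal L\phi_\pm\ge0$, by Eqs.~\eqref{linear} and
\eqref{barrier} and $\mathcal Lx\ge0$. If $\phi_\pm$ were negative somewhere, it would
attain a negative minimum in the finite set $x\le\eps_1\beta$, which contradicts the
maximum principle. Thus $\phi_\pm\ge0$, and
$|\delta f|\le Cx^{2\alpha}(x/\beta)^{\nu'}$ for $x\le\beta$. By Eqs.~\eqref{df} and
\eqref{apriori} this is $(A_{\nu'})$.

Finitely many repetitions of this step give $(A_\nu)$ for any $\nu<1$. Since
$D=G/G_c-1$, Eq.~\eqref{time} then proves Eq.~\eqref{conf}.

\subsection{Neighboring frequencies}

With $x=n-\frac12$ we have $\log(r_n/r_n^c)=\zeta(x+1)-\zeta(x)$. For $x\ge\beta$,
Eq.~\eqref{ratio} follows from Eq.~\eqref{zeta}. For $x<\beta$, put
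$b=(x/\beta)^{3/10}$ and $k=\lceil xb\rceil$. At the three half-integers $x$, $x+k$,
$x+2k$, which are at most $7x$, the bounds $(A_{9/10})$ and \eqref{zeta} give
$|\zeta|\le Cb^3$. We interpolate $\zeta$ at these points by a quadratic polynomial,
and bound the remainder with $|\zeta'''|\le Cx^{-3}$. This gives
\[
 |\zeta(x+1)-\zeta(x)|\le C\,\frac{b^3}k+C\,\frac{(k-1)(2k-1)}{x^3}\le C\,\frac{b^2}x ,
\]
where we used $(k-1)(2k-1)\le3(k-1)^2\le3x^2b^2$. This proves Eq.~\eqref{ratio}.

\section{The zero temperature solution}

\subsection{Existence, uniqueness and convergence}

Let $\rho_\beta$ be the image of $\rho_G$ under $\eps\mapsto\eps/\beta$. It is a
probability measure, and
\[
 \hat g(\omega)\equiv\beta\,\widetilde G(\beta\omega/2\pi)
 =\int\frac{\omega\,\rho_\beta(d\eps)}{\omega^2+\eps^2}.
\]
The function $\hat\sigma(\omega)=\beta^{-1}\widetilde\Sigma(\beta\omega/2\pi)$ has the
same form, with the rescaled Lehmann measure of $G^{q-1}$, whose mass is $2^{2-q}$. At
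$\omega=\omega_x/\beta$ we have $1/\hat g=\omega+\hat\sigma$, and hence
$\omega^2(1-\omega\hat g)=\omega^2\hat g\hat\sigma\le2^{2-q}$. Letting $x\to\infty$
gives $\int\eps^2\rho_\beta(d\eps)\le2^{2-q}$. The family $\rho_\beta$ is therefore
tight.

Let $\rho$ be a weak limit along a sequence $\beta\to\infty$. In these units the
kernel of Eq.~\eqref{lehmann} is
\[
 \frac12e^{-\eps\tau}+\frac{\sinh\eps\tau}{1+e^{\beta\eps}},
\]
and the second term is at most $\tau/(\beta-\tau)$. Thus
$G(\tau/\beta)\to G_0(\tau)=\frac12\int e^{-\eps\tau}\rho(d\eps)$. By the continuity
theorem for Laplace transforms, the measure of $G^{q-1}$ converges weakly to
$2^{2-q}\rho^{*(q-1)}$. It follows that $\hat g$, $\hat\sigma$ and their derivatives
converge locally uniformly on $\omega>0$. The Matsubara frequencies become dense, so
$\rho$ solves Eq.~\eqref{sd0}.

For uniqueness, note that any solution has $g_0\sigma_0\le1$. As in appendix A, this
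implies $G_0^q\le\min(1,\tau^{-2})$. We use the integral
\[
 \int_0^\infty\frac{\omega^2\,d\omega}{(\omega^2+\eps^2)(\omega^2+\eps'^2)}
 =\frac\pi2\int_0^\infty e^{-(\eps+\eps')\tau}d\tau .
\]
For two solutions, labeled 1 and 2, it gives
\[
 \int_0^\infty(g_1-g_2)(\sigma_1-\sigma_2)\,d\omega
 =2\pi\int_0^\infty(G_1-G_2)(G_1^{q-1}-G_2^{q-1})\,d\tau\ge0,
\]
where each of the four products is integrable. The integrand on the left equals
$-(g_1-g_2)^2/(g_1g_2)$. Hence both sides vanish and the two solutions coincide. In
particular the whole family $\rho_\beta$ converges.

\subsection{The bound $y>-1/4$}

Fix $\omega>0$ and measure $\eps$ in units of $\omega$. From Eq.~\eqref{sd0},
\begin{align*}
 4\omega g_0'-g_0&=\frac1\omega\int p_1\,d\rho, &
 p_1(\eps)&=\frac{3\eps^2-5}{(1+\eps^2)^2},\\
 4\omega\sigma_0'+\sigma_0&=\frac1\omega\int p_2\,d\rho_\Sigma, &
 p_2(\eps)&=\frac{5\eps^2-3}{(1+\eps^2)^2}.
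\end{align*}
Suppose that $y(\omega)\le-\frac14$, that is, $\int p_1\,d\rho\ge0$. We claim that
\begin{equation}\label{shift}
 \int p_2(\eps+t)\,\rho(d\eps)\ge0\qquad\text{for every }t\ge0 .
\end{equation}
For $t^2\ge\frac35$ the integrand is nonnegative. For $t^2<\frac35$ it is enough to
show that $p_2(\eps+t)\ge\frac35p_1(\eps)$ for all $\eps\ge0$. There are two cases.

If $\eps^2\le\frac53$, then $p_1(\eps)\le0$, and we may assume that $p_2(\eps+t)<0$.
The function $p_2$ is increasing on the interval where it is negative, so
$p_2(\eps+t)\ge p_2(\eps)\ge\frac35p_1(\eps)$.

If $\eps^2>\frac53$, then $\eps+t\le\frac85\eps$. The function $\eps^2p_2(\eps)$ is
positive and increasing in this range, so
$p_2(\eps+t)\ge\frac{25}{64}p_2(\eps)\ge\frac35p_1(\eps)$.

This proves Eq.~\eqref{shift}. Since $\rho_\Sigma$ is the convolution of $\rho$ with a
positive measure on $[0,\infty)$, we get $\int p_2\,d\rho_\Sigma\ge0$, that is,
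$\omega\sigma_0'\ge-\sigma_0/4$. But then
\[
 y=\frac{\omega+\omega\sigma_0'}{\omega+\sigma_0}
 \ge\frac{\omega-\sigma_0/4}{\omega+\sigma_0}>-\frac14,
\]
contrary to our assumption. Hence $y(\omega)>-\frac14$ for all $\omega>0$.

\end{document}
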